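\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\mathrm{P}}
\newcommand{\np}{\mathrm{NP}}
\newcommand{\conp}{\mathrm{coNP}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\coNE}{\mathrm{coNE}}
\newcommand{\dtime}{\mathrm{DTIME}}
\newcommand{\sat}{\mathrm{SAT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Lock}{\mathrm{Lock}}
\newcommand{\mred}{\leq^p_{\mathrm m}}
\newcommand{\tred}{\leq^p_{\mathrm T}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\bits}{\{0,1\}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}

\title{Cook Completeness Differs from Karp Completeness\\ Unless $\NE=\coNE$}
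\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cook versus Karp--Levin problem asks whether some set is NP-complete under Turing reductions but not under many-one reductions. Such sets have so far been obtained only from hypotheses under which NP requires time $2^{n^{\epsilon}}$. We obtain one from the assumption $\NE\neq\coNE$, which is not known to imply any such bound. Our set is not even complete under bounded truth-table reductions. Consequently, the two completeness notions differ if there is no optimal propositional proof system, or if first-order spectra are not closed under complementation. A second theorem derives the separation from a single worst-case hypothesis that is implied by the measure, bi-immunity, and worst-case search hypotheses used earlier. The proofs have parallels with the telescoping and easy-hard arguments that Hemaspaandra, Hemaspaandra, and Hempel developed for bounded-query hierarchies.
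\end{abstract}

\section{Introduction}

Is every set that is NP-complete in the sense of Cook also NP-complete in the sense of Karp and Levin? If not, how much must one assume in order to prove it? These questions go back to the comparison of polynomial-time reducibilities by Ladner, Lynch, and Selman~\cite{LLS75}. For deterministic exponential time, the completeness notions are known to differ outright~\cite{KM81,Wat87}. For NP some assumption is needed at present, since a nontrivial set that is Turing complete but not many-one complete would show that $\p\neq\np$.

Selman~\cite{Sel79} showed that separations between exponential-time classes make the \emph{reducibilities} differ at the level of NP, but the sets he uses are not complete. Separating the \emph{completeness} notions has taken much more. The first such result is due to Lutz and Mayordomo.

\begin{theorem}[\cite{LM96}]\label{t:lm}
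If $\np$ does not have $p$-measure zero, then some set is $\tred$-complete but not $\mred$-complete for $\np$.
\end{theorem}

One may hope to improve this theorem in two ways. First, its hypothesis gives NP a set that is hard on almost every input, and one would prefer hardness in the worst case. Second, its hypothesis makes NP exponentially hard, and one would prefer to assume only that two standard classes are unequal. A series of papers has made progress on the first point. To our knowledge the second has remained open, and it is the problem that we solve here. We fix some notation before describing the earlier work.

\begin{definition}
\begin{enumerate}
\item $\E=\dtime(2^{O(n)})$ and $\NE=\mathrm{NTIME}(2^{O(n)})$. The class $\E^{\np}$ consists of the sets decidable in deterministic time $2^{O(n)}$ with a $\sat$ oracle. A \emph{tally} set is a subset of $1^*$.
\item $\mred$ and $\tred$ denote polynomial-time many-one and Turing reducibility. A polynomial-time Turing reduction is \emph{frugal} if, for some constants $c<1$ and $d$, it makes at most $c\log_2N+d$ queries on each input of length $N\geq1$.
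\item A set is \emph{$\calC$-bi-immune}, for a class $\calC$, if neither it nor its complement has an infinite subset in $\calC$.
\end{enumerate}
\end{definition}

Many-one, bounded truth-table, and bounded Turing reductions are all frugal. Also, $\NE\cup\coNE\subseteq\E^{\np}$ and $\E^{\np}$ is closed under complementation, so $\NE\neq\coNE$ implies $\NE\neq\E^{\np}$.

The closest earlier results are the following (see also~\cite{AB00,PS02,HPV08}).

\begin{theorem}\label{t:earlier}
Each of the following implies that some set is $\tred$-complete but not $\mred$-complete for $\np$.
\begin{enumerate}
\item\label{i:ps} \textup{(\cite{PS04})} For some $\epsilon>0$, $\np$ contains a $\dtime(2^{n^\epsilon})$-bi-immune set.
\item\label{i:ghp} \textup{(\cite{GHP12})} Some one-way permutation is secure against circuits of subexponential size, and $\np\cap\conp$ contains a suitably hard tally set.
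\item\label{i:mp} \textup{(\cite{MP14})} For some $c>1$ and $\beta>0$, a nondeterministic machine accepts every string in time $O(2^{2^{n^c}})$, but no bounded-error probabilistic machine finds its accepting computations in time $O(2^{2^{\beta2^{n^c}}})$.
\end{enumerate}
\end{theorem}

All of these hypotheses fail if $\np\subseteq\bigcap_{\epsilon>0}\dtime(2^{n^\epsilon})$. We prove the following two results.

\begin{enumerate}
\item If $\NE\neq\coNE$, or even if $\NE\neq\E^{\np}$, then some $\tred$-complete set for NP is not complete under frugal reductions.
\item If for some $\epsilon>0$ some tally set in $\p^{\np}$ is not in $\dtime(2^{n^\epsilon})$, then some $\tred$-complete set for NP is not $\mred$-complete.
\end{enumerate}

The first result needs no quantitative hardness assumption. The hypothesis of the second follows from that of Theorem~\ref{t:lm} and from each of parts~\ref{i:ps} and~\ref{i:mp} of Theorem~\ref{t:earlier}. We do not obtain the separation from $\p\neq\np$ alone, and that question remains open.

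Here is the idea. Pavan and Selman~\cite{PS02} attach to each instance of $\sat$ a key that is hard to find. A Turing reduction can search for the key before using it, and a many-one reduction cannot. This approach needs keys that always exist and can be recognized. It also needs exponential hardness, so that a reduction that asks only short queries can be simulated by brute force. The assumption $\NE\neq\coNE$ supplies neither, since what it makes hard is certifying that a witness does \emph{not} exist.

We overcome both difficulties with two ideas that have counterparts in the work of Hemaspaandra, Hemaspaandra, and Hempel~\cite{HHH99}. The first idea is telescoping. The NP conditions ``there is a solution at least as good as $y$'' are nested, and we make $\sat$ visible only at the last level at which the condition holds. The second idea is an easy-hard argument in which one never decides which case one is in. A query is hard if its key commits to a solution of the problem we care about. Otherwise it is easy, and then it is short. A reduction that gets by with easy queries compresses its input, while a hard query is useful only if the solution in it is optimal. We cannot test optimality, so we answer every hard query as though its solution were not optimal. This can be a mistake only when the statement that we are trying to certify is true.

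We close the introduction with further credits. The easy-hard technique is due to Kadin~\cite{Kad88}. The device of making one procedure safe in both cases comes from Buhrman and Fortnow~\cite{BF99} and is extended in~\cite{HHH99}. To turn compression into certificates we use the covering argument of Fortnow and Santhanam~\cite{FS11}, whose relevance to NP-complete sets was noticed in~\cite{GHP12}. That argument ordinarily produces nonuniform advice. We make the advice checkable by building it one level of a search tree at a time. For kernelization, lower bounds under the uniform assumption $\np\neq\conp$ have recently been obtained in~\cite{Ker26}; we use no result of that paper. Section~\ref{s:det} also uses Selman's left cuts and his method of searching with a selector~\cite{Sel79}.

\section{Main Result: A Separation from $\NE\neq\coNE$}\label{s:main}

We begin with a definition and a standard lemma in the style of Krentel~\cite{Kre88}. Strings of equal length are compared lexicographically. Tuples are encoded injectively, in length linear in the number of components plus their total length.

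\begin{definition}
A \emph{tally optimization problem} $F$ consists of a nondecreasing polynomial $p$ with $p(n)\geq n$ and sets $F_n\subseteq\bits^{p(n)}$, $n\geq1$, such that $0^{p(n)}\in F_n$ and $\{\pair{1^n,y}\mid y\in F_n\}\in\p$. We write $\opt(n)$ for the largest string in $F_n$, and we put
\[
\OPT_F=\{\pair{1^n,\opt(n)}\mid n\geq1\}.
\]
\end{definition}

\begin{lemma}\label{l:opt}
For every tally set $T\in\p^{\np}$ there is a tally optimization problem such that whether $1^n\in T$ can be decided in polynomial time from $1^n$ and $\opt(n)$.
\end{lemma}

\begin{proof}
Let $D$ decide $T$ with oracle $\sat$. We may assume that, whatever answers it receives, $D(1^n)$ runs in polynomial time and asks exactly $q=q(n)\geq n$ queries, each with at most $q$ variables, where $q$ is a nondecreasing polynomial. Consider strings $a_1\cdots a_qz_1\cdots z_q$ with $a_i\in\bits$ and $z_i\in\bits^q$. Put such a string in $F_n$ if, when $D(1^n)$ is given the answers $a_1,\dots,a_q$, the assignment $z_i$ satisfies the $i$th query whenever $a_i=1$. The all-zero string qualifies.

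The answers in $\opt(n)$ are all correct. Otherwise let $a_i$ be the first incorrect one. Answers 1 are backed by assignments, so $a_i=0$ and the $i$th query is satisfiable. Changing $a_i$ to 1, supplying a satisfying $z_i$, and setting all later answers to 0 gives a larger member of $F_n$, which is impossible. So $D(1^n)$ can be simulated from $\opt(n)$.
\end{proof}

Our main result is the following.

\begin{theorem}\label{t:main}
If $\NE\neq\E^{\np}$, and in particular if $\NE\neq\coNE$, then there is a $\tred$-complete set for $\np$ that is not hard for $\np$ under frugal reductions.
\end{theorem}

The work lies in the next theorem, which has no unproven hypothesis.

\begin{theorem}\label{t:key}
For every tally optimization problem $F$ there is a $\tred$-complete set $L$ for $\np$ such that, if every set in $\np$ has a frugal reduction to $L$, then $\OPT_F\in\np$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
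Choose $A\in\E^{\np}-\NE$. Let $\nu(x)$ be the integer with binary representation $1x$, and let $T=\{1^{\nu(x)}\mid x\in A\}$. Since $2^{|x|}\leq\nu(x)<2^{|x|+1}$, we have $T\in\p^{\np}-\np$ (this is Book's translation~\cite{Boo74}). Take $F$ from Lemma~\ref{l:opt} and $L$ from Theorem~\ref{t:key}. If $L$ were hard under frugal reductions, then an NP machine could guess $\opt(n)$, verify it, and decide from it whether $1^n\in T$. That would put $T$ in $\np$.
\end{proof}

The sets that we construct in this section and the next are built as follows.

\begin{definition}\label{d:lock}
Let $F$ be a tally optimization problem, and let $\ell$ be a function such that $1^m\mapsto1^{\ell(m)}$ is polynomial-time computable. A \emph{key} for a string $x$ is a tuple $w=(y_1,\dots,y_{\ell(|x|)})$ with $y_i\in F_i$ for all $i$. The key is \emph{perfect} if $y_i=\opt(i)$ for all $i$; in particular, the empty tuple is perfect. Define
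\[
\Lock(F,\ell)=\{\pair{x,w}\mid w\text{ is a key for }x\text{, and }(x\in\sat\text{ or }w\text{ is not perfect})\}.
\]
\end{definition}

Keys can be recognized in polynomial time. A key is shown to be imperfect by exhibiting an index $i$ and a member of $F_i$ larger than $y_i$. Hence $\Lock(F,\ell)\in\np$. A query without a key gets the answer ``no,'' a query with an imperfect key gets the answer ``yes,'' and only a query with the perfect key says anything about $x$.

\begin{proof}[Proof of Theorem~\ref{t:key}]
The set of pairs $\pair{1^i,u}$ such that $u$ is a prefix of a member of $F_i$ is in NP. Fix a many-one reduction from it to $\sat$. Let $s$ be a strictly increasing polynomial, with $s(i)\geq i$, that bounds the length of the formula produced from $\pair{1^i,u}$ whenever $|u|\leq p(i)$. Put
\[
\ell(m)=|\{i\geq1\mid s(i)<m\}|\qquad\text{and}\qquad L=\Lock(F,\ell).
\]

We first show that $\sat\tred L$. Suppose that $\opt(1),\dots,\opt(i-1)$ are known. A formula of length $m\leq s(i)$ has $\ell(m)\leq i-1$. So we can write down its perfect key and learn, with one query to $L$, whether it is satisfiable. A prefix search with $p(i)$ such formulas yields $\opt(i)$. On input $x$, we compute $\opt(1),\dots,\opt(\ell(|x|))$ in this way and then ask about $x$ with its perfect key. Since $\ell(|x|)\leq|x|$, this takes polynomial time. Thus $L$ is $\tred$-complete for NP.

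Now assume that every set in NP has a frugal reduction to $L$. Given $n$ and $y\in F_n$, call a string $u$ \emph{dead} if it is not a prefix of any member of $F_n$ larger than $y$. Then $y=\opt(n)$ if and only if the empty string is dead. The set
\[
B=\{\pair{1^n,y,u_1,\dots,u_t}\mid t\geq1,\ y\in F_n,\text{ and some }u_i\text{ is not dead}\}
\]
is in NP. Let $M$ reduce $B$ to $L$ with at most $c\log_2N+d$ queries on inputs of length $N$. We may take $c$ to be rational with $0<c<1$, and $d$ to be a nonnegative integer. We may also assume that $M$ keeps to its time and query bounds whatever answers it receives, by having it reject when it is about to exceed them.

Fix $n$ and $y\in F_n$. Let $t=t(n)$ be a polynomial that we will specify shortly. From now on, a \emph{tuple} is a sequence $\bu=(u_1,\dots,u_t)$ of strings of length at most $p(n)$, and we write $z(\bu)=\pair{1^n,y,u_1,\dots,u_t}$. There is an integer constant $a\geq1$ such that $|z(\bu)|\leq a\,t\,p(n)$.

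We sort the possible queries of $M$ into three kinds. A query is \emph{void} if it is not of the form $\pair{x,w}$ with $w$ a key for $x$. A query that is not void is \emph{easy} if its key has fewer than $n$ components, and \emph{hard} otherwise. If $\pair{x,w}$ is easy, then $\ell(|x|)<n$, so $|x|\leq s(n)$, and $w$ consists of fewer than $n$ strings of length at most $p(n)$. Hence there is a polynomial $r\geq1$, which does not depend on $t$, such that every easy query has length at most $r(n)$.

The \emph{signature} $\sigma(\bu)$ of a tuple is the decision tree obtained by simulating $M$ on $z(\bu)$ as follows.
\begin{enumerate}
\item At a void query, continue with the answer ``no.''
\item At a hard query whose key has $n$th component at most $y$, continue with the answer ``yes.''
\item At a hard query whose key has $n$th component larger than $y$, abandon the whole simulation. The signature is then undefined.
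\item At an easy query, create a node labeled with that query, and explore both answers.
\item When $M$ halts, create a leaf labeled with its verdict.
\end{enumerate}

With $N=|z(\bu)|$, the tree has at most $2^dN^c$ leaves. So it is computable in polynomial time. Moreover, for some integer constant $b\geq1$, it can be encoded by a string of length at most
\[
b\,r(n)\,N^c\ \leq\ a\,b\,r(n)\,p(n)\,t^c .
\]
Choose an integer $e\geq1/(1-c)$ and let $t=(2ab\,r(n)\,p(n))^e$. Then $t^{1-c}\geq2ab\,r(n)\,p(n)$, and so every signature has an encoding of length at most $t/2$. We have now specified $t$. Signatures have the following two properties.

\begin{quote}
\textbf{Fact 1.} If $y\neq\opt(n)$, and $\sigma(\bu)$ and $\sigma(\bv)$ are defined and equal, then $z(\bu)\in B$ if and only if $z(\bv)\in B$.

\medskip
\textbf{Fact 2.} If $y=\opt(n)$, then every tuple has a signature, and there are at most $2^t$ different signatures.
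\end{quote}

To see Fact~1, note that a key whose $n$th component is at most $y$ is imperfect, because $y<\opt(n)$. So the answers supplied in step~2 are the true answers of $L$. The same is always true of step~1. Therefore, if we walk down the tree $\sigma(\bu)$ using the true answers of $L$ at its nodes, we reach the verdict of $M^L$ on $z(\bu)$. That verdict thus depends only on the tree. For Fact~2, note that step~3 cannot occur when $F_n$ has no member larger than $y$. The bound on the number of signatures follows from our choice of $t$.

When $y=\opt(n)$, the answers supplied in step~2 may be wrong, and the signatures may say nothing about $B$. This does no harm. In that case we will use only that signatures are few, through the following lemma. Its proof is deferred until the present proof is finished.

\begin{lemma}[after \cite{FS11}]\label{l:cover}
Let $j\geq0$ and $t\geq1$, and let $\sigma$ be a function on $(\bits^j)^t$ that takes at most $2^t$ values. There is a set $R\subseteq(\bits^j)^t$ with $|R|\leq j+1$ such that every $u\in\bits^j$ is an entry of some $\bu\in(\bits^j)^t$ with $\sigma(\bu)\in\sigma(R)$.
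\end{lemma}

We can now describe the certificates for $\OPT_F$. A \emph{derivation} for $(n,y)$ is a list of strings of length at most $p(n)$ in which each string $u$ is justified by one of three rules.
\begin{description}
\item[(R1)] $|u|=p(n)$, and either $u\notin F_n$ or $u\leq y$.
\item[(R2)] Both $u0$ and $u1$ appear earlier in the list.
\item[(R3)] The justification names tuples $\bu$ and $\bv$ such that $u$ is an entry of $\bu$, every entry of $\bv$ appears earlier in the list, and $\sigma(\bu)$ and $\sigma(\bv)$ are defined and equal.
\end{description}
On input $\pair{1^n,y}$, our machine checks that $y\in F_n$ and guesses a list of at most $3t\,(p(n)+1)^2$ strings, with justifications. It accepts if the list is a derivation that contains the empty string. Each justification has polynomial length and can be checked in polynomial time, so this is an NP machine. We claim that, for $y\in F_n$, it accepts if and only if $y=\opt(n)$.

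\begin{description}
\item[($\Rightarrow$)] Suppose that $y\neq\opt(n)$. We show by induction along the list that every string in a derivation is dead. This is immediate for (R1) and (R2). For (R3), all entries of $\bv$ are dead by the induction hypothesis, so $z(\bv)\notin B$. By Fact~1, $z(\bu)\notin B$. So all entries of $\bu$ are dead, including $u$. The empty string is not dead, and hence the machine does not accept.

\item[($\Leftarrow$)] Suppose that $y=\opt(n)$. By Fact~2, Lemma~\ref{l:cover} applies to $\sigma$ on $(\bits^j)^t$ for each $j$ with $0\leq j\leq p(n)$. Let $R_j$ be the resulting set of tuples, and let $E_j\subseteq\bits^j$ be the set of all their entries. Then $|E_j|\leq(j+1)t$. Since $R_0$ is not empty, $E_0$ consists of the empty string.

Start by listing the members of $E_{p(n)}$. Each is justified by (R1), because $y$ is the largest member of $F_n$. Now suppose that $E_{j+1}$ has been listed, and let $u\in E_j$. By the choice of $R_{j+1}$, each of $u0$ and $u1$ is an entry of a tuple whose signature equals that of some $\bv\in R_{j+1}$. All entries of $\bv$ are already in the list. So we may list $u0$ and $u1$ by (R3), and then $u$ by (R2). We do this for every $u\in E_j$, for $j=p(n)-1,\dots,0$ in turn. The result is a derivation that contains the empty string, and its length is at most
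\[
\sum_{j=0}^{p(n)}3(j+1)t\ \leq\ 3t\,(p(n)+1)^2 .
\]
\end{description}
Thus $\OPT_F\in\np$.
\end{proof}

It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{l:cover}]
Start with $R=\emptyset$. Call a string $u\in\bits^j$ covered if it is an entry of some $\bu$ with $\sigma(\bu)\in\sigma(R)$. Suppose that the set $U$ of uncovered strings is not empty. Some value of $\sigma$ is taken by at least $|U|^t/2^t$ members of $U^t$. Let $U'\subseteq U$ be the set of entries of those members. They all lie in $(U')^t$, so $|U'|^t\geq|U|^t/2^t$, that is, $|U'|\geq|U|/2$. Adding any one of them to $R$ covers all of $U'$. Each addition therefore at least halves the number of uncovered strings, and after at most $j+1$ additions there are none.
\end{proof}

\section{A Separation from Deterministic Hardness}\label{s:det}

The hypothesis of Theorem~\ref{t:main} is not known to be comparable with the earlier ones. The next theorem uses the same lock to weaken those hypotheses directly. Easy queries will now be short enough for exhaustive search. To arrange this we need keys that reach far beyond the length of the formula, and such keys can no longer be found from shorter formulas. We therefore add a left cut from which they can be read.

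\begin{theorem}\label{t:det}
Let $\epsilon>0$. If some tally set in $\p^{\np}$ is not in $\dtime(2^{n^\epsilon})$, then there is a $\tred$-complete set for $\np$ that is not $\mred$-complete.
\end{theorem}

\begin{proof}
Let $T$ be such a tally set, and take $F$ from Lemma~\ref{l:opt}. Choose an integer $k>1/\epsilon$, and let $\ell(m)=m^k$. Let $\alpha$ be the infinite sequence $\opt(1)\,\opt(2)\cdots$, and put
\[
C=\{u\mid u0^\omega\leq\alpha\}\qquad\text{and}\qquad
L=\{0q\mid q\in\Lock(F,\ell)\}\cup\{1u\mid u\in C\}.
\]
A string $u$ is in $C$ if and only if there are $y_i\in F_i$, $1\leq i\leq|u|$, such that $u$ is at most the length-$|u|$ prefix of $y_1\cdots y_{|u|}$. So $C$ and $L$ are in NP. If $u$ is a prefix of $\alpha$, then the next bit of $\alpha$ is 1 exactly when $u1\in C$. Hence polynomially many queries to $L$ yield the perfect key for a given formula, and one more query decides the formula. So $L$ is $\tred$-complete for NP.

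Suppose that $L$ is $\mred$-complete. Let $f$ be a many-one reduction to $L$ from the NP set
\[
B=\{\pair{1^n,\tau,v}\mid|\tau|=p(n)\text{ and }v\text{ is a prefix of some }y\in F_n\text{ with }y\geq\tau\}.
\]
We will compute $\opt(1),\opt(2),\dots$ in order. Assume that $\opt(1),\dots,\opt(n-1)$ are known.

Call a string $0\pair{x,w}$, where $w$ is a key for $x$, \emph{easy} if $w$ has fewer than $n$ components and \emph{hard} otherwise. Call a string \emph{void} if it is neither easy nor hard and does not begin with 1. For an easy string we have $|x|<n^{1/k}$, and we know whether $w$ is perfect. So its membership in $L$ can be decided in time $2^{n^{1/k}}n^{O(1)}$.

The following procedure decides whether $\opt(n)\geq\tau$, for a given $\tau\in\bits^{p(n)}$. Start with $v$ empty. While $|v|<p(n)$, compute $q_b=f(\pair{1^n,\tau,vb})$ for $b=0,1$, and carry out the first of these steps that applies.
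\begin{enumerate}
\item If $q_0$ or $q_1$ is hard and its key has $n$th component at least $\tau$, then halt and answer ``yes.''
\item If some $q_b$ does not begin with 1, take the least such $b$ and give $q_b$ a value. The value is ``no'' if $q_b$ is void, ``yes'' if $q_b$ is hard, and the true answer to ``$q_b\in L$?'' if $q_b$ is easy. Append $b$ to $v$ if the value is ``yes,'' and append $1-b$ otherwise.
\item If $q_0=1u_0$ and $q_1=1u_1$, append to $v$ a bit $b$ such that $u_b0^\omega\leq u_{1-b}0^\omega$.
\end{enumerate}
When $|v|=p(n)$, answer ``yes'' if and only if $v\in F_n$ and $v\geq\tau$.

The procedure answers ``yes'' only when it holds a member of $F_n$ that is at least $\tau$. So it is correct if $\opt(n)<\tau$.

Now let $\opt(n)\geq\tau$, and suppose that step~1 never applies. We claim that $\pair{1^n,\tau,v}\in B$ throughout. This holds at the start. If it holds for $v$ with $|v|<p(n)$, then at least one of $q_0$ and $q_1$ is in $L$. In step~2, the key of a hard $q_b$ has $n$th component less than $\tau$, and so is imperfect. The value given to $q_b$ is therefore correct in all three cases, and the bit appended preserves the claim. In step~3, at least one of $u_0$ and $u_1$ is in $C$. Since $C$ is closed downward, the chosen $u_b$ is in $C$, and again the claim is preserved. So the final $v$ is a member of $F_n$ with $v\geq\tau$, and the procedure answers ``yes.''

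Binary search with $p(n)$ calls to this procedure gives $\opt(n)$. Computing all of $\opt(1),\dots,\opt(n)$ therefore takes time $2^{n^{1/k}}n^{O(1)}$. By Lemma~\ref{l:opt} and the choice of $k$, we get $T\in\dtime(2^{n^\epsilon})$, a contradiction.
\end{proof}

We now check that the earlier hypotheses imply that of Theorem~\ref{t:det}. Let $A\in\np$ be $\dtime(2^{n^\epsilon})$-bi-immune. One of $A\cap1^*$ and $1^*-A$ is infinite, so the tally set $A\cap1^*$ is not in $\dtime(2^{n^\epsilon})$. This covers part~\ref{i:ps} of Theorem~\ref{t:earlier}. It also covers Theorem~\ref{t:lm}, since the $\dtime(2^n)$-bi-immune sets have $p$-measure one~\cite{May94}.

For part~\ref{i:mp} of Theorem~\ref{t:earlier}, encode each pair of an input and a bit position as a tally string whose length is polynomially related to the machine's running time. The bits of the lexicographically largest accepting computations then form a tally set in $\p^{\np}$. If that set were in $\dtime(2^{n^\epsilon})$ for every $\epsilon>0$, then accepting computations could be found within the forbidden time bound.

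\section{Conclusions}

We have shown that if every $\tred$-complete set for NP is $\mred$-complete, then both of the following hold.
\begin{enumerate}
\item $\NE=\coNE=\E^{\np}$.
\item Every tally set in $\p^{\np}$ is in $\dtime(2^{n^\epsilon})$ for every $\epsilon>0$.
\end{enumerate}
The first conclusion already follows if every $\tred$-complete set is complete under frugal reductions. It connects the Cook versus Karp--Levin problem with several other long-standing conjectures.

\begin{corollary}
Each of the following implies that some $\tred$-complete set for $\np$ is not complete under many-one reductions, or even under bounded truth-table reductions.
\begin{enumerate}
\item $\mathrm{NEXP}\neq\mathrm{coNEXP}$.
\item The complement of some first-order spectrum is not a spectrum.
\item There is no optimal propositional proof system.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{t:main}, it suffices to see that $\NE=\coNE$ refutes each statement. For the first, this is padding. For the second, Jones and Selman~\cite{JS74} proved that a set of positive integers is a spectrum exactly when the set of its binary representations is in $\NE$. For the third, Kraj\'{\i}\v{c}ek and Pudl\'ak~\cite{KP89} proved that if $\NE=\coNE$, then some propositional proof system simulates every other one with at most a polynomial increase in proof length.
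\end{proof}

Two questions remain. Both of our hypotheses assert hardness on tally inputs, and we do not know whether $\p\neq\np$, or even an infinite polynomial hierarchy, suffices. Also, our Turing reductions make polynomially many queries. Under their stronger hypotheses, \cite{LM96} and~\cite{PS04} separate two-query completeness from many-one completeness, and~\cite{PS02} separates Turing completeness from truth-table completeness. We do not know whether these finer separations follow from $\NE\neq\coNE$.

\end{document}
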